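\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title[Higher diameters and Neumann eigenvalues]{The Payne--Weinberger Inequality for All Neumann Eigenvalues and Sharp Domain Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
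Let $\Omega_1\subset\Omega_2$ be bounded convex domains in $\R^d$, $d\ge2$. We prove that their nonzero Neumann eigenvalues satisfy
\[
\mu_k(\Omega_1)>\frac{\pi^2}{4j_{d/2-1,1}^2}\,\mu_k(\Omega_2)\qquad\text{for all }k\ge1 .
\]
No larger constant independent of $k$ is possible. The proof rests on an extension of the Payne--Weinberger and Zhong--Yang inequalities to the whole spectrum: $\mu_k\ge\pi^2/D_k^2$, where $D_k$ is a min--max diameter that depends only on the distance function. This bound is sharp for every $k$. We obtain it from Kantorovich potentials and localization, and we derive a companion upper bound from the Borsuk--Ulam theorem. Finally, we show that the best monotonicity constant for a given index $k$ is of order $d^{-2}\log^2(1+\min\{k,d\})$.
\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge2$ and a bounded open convex set $\Omega\subset\R^d$. Listed with multiplicity, the eigenvalues of
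\[
\begin{cases}
-\Delta u=\mu u&\text{in }\Omega,\\
\partial_\nu u=0&\text{on }\partial\Omega
\end{cases}
\]
form a sequence $0=\mu_0<\mu_1\le\mu_2\le\cdots$. If $u_0,u_1,\dots$ are corresponding orthonormal real eigenfunctions, then
\begin{equation}\label{eq:variational}
\mu_k(\Omega)=\min\left\{\frac{\int_\Omega|\nabla u|^2}{\int_\Omega u^2}:
0\ne u\in H^1(\Omega),\ u\perp u_0,\dots,u_{k-1}\right\}.
\end{equation}
We write $j=j_{d/2-1,1}$ for the first positive zero of the Bessel function $J_{d/2-1}$.

The diameter controls the first nonzero eigenvalue from both sides:
\begin{equation}\label{eq:first}
\frac{\pi^2}{\diam(\Omega)^2}\le\mu_1(\Omega)\le\frac{4j^2}{\diam(\Omega)^2}.
\end{equation}
The lower bound is due to Payne and Weinberger \cite{PW60} (see also \cite{Beb03}), and the upper bound to Cheng \cite{Che75} and Kr\"oger \cite{Kro99}. Both constants are optimal among convex domains in $\R^d$. On closed manifolds of nonnegative Ricci curvature, the lower bound is the theorem of Zhong and Yang \cite{ZY84}, which sharpened work of Li and Yau \cite{LY80}. Remainder terms in \eqref{eq:first} are studied in \cite{ABF24,WX24,BGH26}, and sharp bounds for $\mu_2/\mu_1$ and $\mu_3/\mu_1$ were recently found in \cite{TZ26}.

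Unlike Dirichlet eigenvalues, Neumann eigenvalues may decrease when the domain shrinks. The extent of this failure is measured by
\[
\alpha_{k,d}=\inf\left\{\frac{\mu_k(\Omega_1)}{\mu_k(\Omega_2)}:
\Omega_1\subset\Omega_2\subset\R^d\text{ bounded, open and convex}\right\}.
\]
Funano \cite{Fun23} proved that $\alpha_{k,d}\ge c/d^2$ with a universal $c>0$; see \cite{Fun26} for applications. Freitas and Kennedy \cite{FK25} showed that $\alpha_{1,d}=\pi^2/(4j^2)$, and gave upper and lower bounds for $k\ge2$ that do not match. Related shape optimization problems are treated in \cite{CFHLLS25}. Li, Sun and Wang \cite{LSW26} proved that no factor is lost when $k=1$, $d=2$ and $\Omega_2$ is a sufficiently elongated minimum-area enclosing rectangle of $\Omega_1$. Our first result answers the general question behind these works: it gives the exact factor that can be lost under inclusion, over the whole spectrum.

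\begin{theorem}\label{thm:mono}
Let $\Omega_1\subset\Omega_2$ be bounded open convex sets in $\R^d$, $d\ge2$. Then, for every $k\ge1$,
\[
\mu_k(\Omega_1)>\frac{\pi^2}{4j_{d/2-1,1}^2}\,\mu_k(\Omega_2).
\]
Moreover, $\min_{k\ge1}\alpha_{k,d}=\pi^2/(4j_{d/2-1,1}^2)$.
\end{theorem}

The constant is $0.4266\ldots$ in the plane and $1/4$ in $\R^3$.

The case $k=1$ follows from \eqref{eq:first}, because the diameter is monotone under inclusion. For $k\ge2$, the usual substitute for the diameter is the largest number $p_k$ such that $\overline\Omega$ contains $k+1$ points at mutual distances at least $p_k$. Voronoi cells and disjoint balls give
\[
\frac{\pi^2}{4p_k^2}\le\mu_k\le\frac{4j^2}{p_k^2},
\]
which loses a factor of $4$ against \eqref{eq:first}. We avoid this loss by using a different quantity.

For a compact metric space $X$, let $\Lip(X)$ be the set of real $1$-Lipschitz functions on $X$ with the uniform topology, and put $\osc f=\max f-\min f$. We define the \emph{$k$-th diameter} of $X$ by
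\begin{equation}\label{eq:Dk}
D_k(X)=\sup_F\ \min_{\theta\in S^{k-1}}\osc F_\theta,
\end{equation}
where $F$ ranges over the continuous maps $S^{k-1}\to\Lip(X)$ with $F_{-\theta}=-F_\theta$. Thus $D_1(X)=\diam X$. Min--max values of this kind go back to Gromov \cite{Gro88}, and they also arise as eigenvalues of the $\infty$-Laplacian \cite{JL05}.

We call $M$ \emph{admissible} if it is a bounded open convex set in $\R^d$, or a closed connected Riemannian $d$-manifold of nonnegative Ricci curvature, with $d\ge2$. We abbreviate $D_k(\overline M)$ to $D_k(M)$. Our second result extends \eqref{eq:first} to all eigenvalues with the same two constants.

\begin{theorem}\label{thm:main}
Let $M$ be admissible and of dimension $d$. Then, for every $k\ge1$,
\begin{equation}\label{eq:main}
\frac{\pi^2}{D_k(M)^2}\le\mu_k(M)\le\frac{4j_{d/2-1,1}^2}{D_k(M)^2}.
\end{equation}
If $M$ is a convex domain, the second inequality is strict. The constant $\pi^2$ is optimal for every $k$ and every $d$.
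\end{theorem}

The lower bound has a consequence that does not mention \eqref{eq:Dk}.

\begin{corollary}\label{cor:cover}
If an admissible $M$ is covered by $k$ arbitrary sets of diameter at most $\delta$, then $\mu_k(M)\ge\pi^2/\delta^2$.
\end{corollary}

\begin{remark}
For a partition into convex sets, the corollary follows from \cite{PW60} by Neumann bracketing. That argument does not apply to general covers, and a closed manifold typically has no convex partition. The proof of Theorem~\ref{thm:mono} also applies to manifolds. If $M_1$ and $M_2$ are admissible and $M_1$ is the image of $M_2$ under a $1$-Lipschitz map, it gives $\mu_k(M_1)\ge\pi^2(4j^2)^{-1}\mu_k(M_2)$, where $j$ corresponds to the dimension of $M_2$.
\end{remark}

The constant in Theorem~\ref{thm:mono} is of order $d^{-2}$. For an individual index it can be improved only by a logarithmic factor, which we determine.

\begin{theorem}\label{thm:order}
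There are universal constants $c,C>0$ such that, for all $k\ge1$ and $d\ge2$,
\[
c\,\frac{\log^2(1+\min\{k,d\})}{d^2}\le\alpha_{k,d}\le C\,\frac{\log^2(1+\min\{k,d\})}{d^2}.
\]
\end{theorem}

We do not determine the exact value of $\alpha_{k,d}$ for $k\ge2$, nor whether equality can occur in the lower bound of \eqref{eq:main}.

The lower bound in \eqref{eq:main} uses Klartag's localization theorem \cite{Kla17}, which was applied to the first eigenvalue in \cite{Kla17,CM17}. The new step is to localize all functions in the span of $u_1,\dots,u_k$ at once. Their Kantorovich potentials form, after regularization, a competitor in \eqref{eq:Dk}. Hence one of these functions is localized on geodesics of length at most $D_k$. For the upper bound we superpose Cheng's test functions \cite{Che75} and choose the weights by the Borsuk--Ulam theorem. That theorem has been applied to higher eigenvalues before, for instance in \cite{Gro88,Fun16}.

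Section~\ref{sec:prelim} gives the elementary properties of $D_k$ and recalls the localization theorem. In Section~\ref{sec:estimates} we prove a transport estimate and a subsolution estimate, and we construct the test functions. Section~\ref{sec:proof} contains the proofs of Theorems~\ref{thm:mono} and~\ref{thm:main} and of Corollary~\ref{cor:cover}. Theorem~\ref{thm:order} is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Higher diameters}

We use the Borsuk--Ulam theorem in the form that every continuous odd map $S^{k-1}\to\R^{k-1}$ has a zero.

\begin{lemma}\label{lem:Dk}
Let $X$ and $Y$ be compact metric spaces, and let $k\ge1$.
\begin{enumerate}
\item[(i)] If some map $\iota:X\to Y$ does not decrease distances, then $D_k(X)\le D_k(Y)$.
\item[(ii)] If $X$ contains $k+1$ points at mutual distances at least $\delta$, then $D_k(X)\ge\delta$.
\item[(iii)] If $X$ is covered by $k$ sets of diameter at most $\delta$, then $D_k(X)\le\delta$.
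\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $f\in\Lip(X)$, let $Ef$ be the mean of the two McShane extensions,
\[
Ef(y)=\frac12\inf_{x\in X}\bigl(f(x)+\dist(y,\iota x)\bigr)
+\frac12\sup_{x\in X}\bigl(f(x)-\dist(y,\iota x)\bigr).
\]
Then $Ef\in\Lip(Y)$. Since $|f(x)-f(x')|\le\dist(\iota x,\iota x')$, we have $Ef\circ\iota=f$, and so $\osc Ef\ge\osc f$. The map $E$ is odd and does not increase uniform distances. Composing a competitor in \eqref{eq:Dk} with $E$ proves (i).

(ii) By (i), we may assume that $X$ consists of $k+1$ points with all distances equal to $\delta$. A function on $X$ is then $1$-Lipschitz exactly when its oscillation is at most $\delta$. Identify $S^{k-1}$ with the unit sphere in the space of functions with sum zero, and take $F_\theta=\delta\theta/\osc\theta$.

(iii) Let $A_1,\dots,A_k$ be the covering sets, which we may take nonempty, and let $F$ be a competitor in \eqref{eq:Dk}. The functions
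\[
c_i(\theta)=\tfrac12\Bigl(\sup_{A_i}F_\theta+\inf_{A_i}F_\theta\Bigr)
\]
are continuous and odd. By the Borsuk--Ulam theorem, $c_1(\theta)=\dots=c_k(\theta)$ for some $\theta$. Since $|F_\theta-c_i(\theta)|\le\delta/2$ on $A_i$, it follows that $\osc F_\theta\le\delta$.
\end{proof}

In particular, $0<D_k(M)\le\diam M$ for every admissible $M$.

\subsection{A one-dimensional inequality}

The next lemma is classical. We include its short proof.

\begin{lemma}\label{lem:1d}
Let $V$ be a smooth convex function on a bounded interval $(a,b)$, and put $h=e^{-V}$. If $v\in C^1(a,b)$ satisfies $\int_a^bhv^2<\infty$ and $\int_a^bhv=0$, then
\[
\int_a^bhv^2\le\frac{(b-a)^2}{\pi^2}\int_a^bhv'^2 .
\]
\end{lemma}

\begin{proof}
Let $I\subset(a,b)$ be a compact interval. Let $w$ be a first nonconstant Neumann eigenfunction of $w\mapsto-h^{-1}(hw')'$ on $I$, with eigenvalue $\mu$. The function $z=\sqrt h\,w'$ is a multiple of the normalized flux used in \cite{LSW26}. It vanishes at the endpoints of $I$ and solves
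\[
-z''+\bigl(\tfrac14V'^2+\tfrac12V''\bigr)z=\mu z .
\]
The potential is nonnegative, so $\mu\ge\pi^2/(b-a)^2$. Denoting by $v_I$ the $h$-weighted mean of $v$ on $I$, we obtain
\[
\int_Ih(v-v_I)^2\le\frac{(b-a)^2}{\pi^2}\int_Ihv'^2 .
\]
The function $h$ is bounded, so $v_I\to0$ as $I$ exhausts $(a,b)$. The lemma follows.
\end{proof}

\subsection{Localization}

Let $M$ be admissible, and let $u\in L^1(M)$ have mean zero. A \emph{Kantorovich potential} of $u$ is a maximizer of $\int_Mfu$ over $f\in\Lip(\overline M)$. Theorems 1.4 and 1.5 of \cite{Kla17} hold on geodesically convex manifolds, complete or not, and specialize to the following statement.

\begin{theorem}[Klartag]\label{thm:klartag}
Let $f$ be any Kantorovich potential of $u$. There are a measurable set $T\subset M$, a measure space $(\mathcal I,\tau)$ and measures $m_I$ on $M$, $I\in\mathcal I$, with the following properties.
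\begin{enumerate}
\item[(i)] We have $u=0$ almost everywhere on $M\setminus T$, and
\[
\vol(A\cap T)=\int_{\mathcal I}m_I(A)\,d\tau(I)
\]
for every measurable $A\subset M$.
\item[(ii)] For $\tau$-almost every $I$, the measure $m_I$ is the image of $e^{-V(t)}dt$ under a unit-speed geodesic $\gamma:(a,b)\to M$, where $V$ is smooth and convex and $f(\gamma(t))=t$.
\item[(iii)] For $\tau$-almost every $I$, we have $\int u\,dm_I=0$.
\end{enumerate}
\end{theorem}

\section{Transport and subsolution estimates}\label{sec:estimates}

In this section $M$ is admissible and of dimension $d$. Integrals without a specified measure are taken with respect to volume.

\subsection{The transport estimate}

In the Payne--Weinberger inequality for a given function, the diameter can be replaced by the oscillation of its potential.

\begin{lemma}\label{lem:transport}
Let $u\in H^1(M)\cap C^1(M)$ have mean zero, and let $f$ be a Kantorovich potential of $u$. Then
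\[
\int_Mu^2\le\frac{(\osc f)^2}{\pi^2}\int_M|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:klartag}. For almost every $I$, the function $v=u\circ\gamma$ satisfies the hypotheses of Lemma~\ref{lem:1d}, and $|v'|\le|\nabla u|\circ\gamma$. Since $f(\gamma(t))=t$, we have $b-a\le\osc f$. Hence
\[
\int u^2\,dm_I\le\frac{(\osc f)^2}{\pi^2}\int|\nabla u|^2\,dm_I .
\]
Integrate over $\mathcal I$ and recall that $u$ vanishes almost everywhere outside $T$.
\end{proof}

Kantorovich potentials need not be unique, so we cannot insert them into \eqref{eq:Dk} directly. We use a nearest-point projection instead.

\begin{lemma}\label{lem:selection}
There is a function $u$ in the span of $u_1,\dots,u_k$, with $\int_Mu^2=1$, which has a Kantorovich potential $f$ satisfying $\osc f\le D_k(M)$.
\end{lemma}

\begin{proof}
Let $\Lip_0$ be the set of $f\in\Lip(\overline M)$ with mean zero. It is convex and symmetric, and it is compact in $C(\overline M)$ by the Arzel\`a--Ascoli theorem. The uniform and $L^2$ topologies therefore agree on $\Lip_0$. The nearest-point projection $\Pi:L^2(M)\to\Lip_0$ is continuous and odd.

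For $\theta\in S^{k-1}$, put $u_\theta=\sum_{i=1}^k\theta_iu_i$. For each integer $n\ge1$, the map $\theta\mapsto\Pi(nu_\theta)$ is a competitor in \eqref{eq:Dk}. Hence there is $\theta_n\in S^{k-1}$ such that $f_n=\Pi(nu_{\theta_n})$ satisfies $\osc f_n\le D_k(M)$. Expanding the inequality $\|nu_{\theta_n}-f_n\|_2^2\le\|nu_{\theta_n}-g\|_2^2$ gives
\begin{equation}\label{eq:projection}
\int_Mf_nu_{\theta_n}\ge\int_Mgu_{\theta_n}-\frac1{2n}\int_Mg^2,
\qquad g\in\Lip_0 .
\end{equation}
Along a subsequence, $\theta_n\to\theta$ and $f_n\to f$ uniformly. Then $\osc f\le D_k(M)$, and \eqref{eq:projection} shows that $f$ maximizes $\int_Mgu_\theta$ over $g\in\Lip_0$. Since $u_\theta$ has mean zero, $f$ is a Kantorovich potential of $u=u_\theta$.
\end{proof}

\subsection{The subsolution estimate}

Let $J(s)$ be the multiple of $s^{1-d/2}J_{d/2-1}(s)$ with $J(0)=1$. It solves
\[
J''+\frac{d-1}sJ'+J=0
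\]
and decreases on $[0,j]$ from $1$ to $0$. Given $r>0$, put
\[
\lambda=\frac{j^2}{r^2},\qquad
\phi(s)=\begin{cases}J(js/r),&0\le s\le r,\\ 0,&s>r.\end{cases}
\]
For a probability measure $\sigma$ on $\overline M$, define
\[
\psi_\sigma(x)=\int\phi(\dist(x,y))\,d\sigma(y),
\qquad
\widehat\psi_\sigma=\frac{\psi_\sigma}{\int_M\psi_\sigma}.
\]
The function $\psi_\sigma$ is Lipschitz and nonnegative. It is positive exactly where $\dist(x,\supp\sigma)<r$. Since $\phi(\dist(x,y))$ is uniformly continuous, both $\psi_\sigma$ and $\widehat\psi_\sigma$ depend continuously on $\sigma$, from the weak topology to $C(\overline M)$.

\begin{lemma}\label{lem:subsolution}
For every probability measure $\sigma$ on $\overline M$,
\[
\int_M|\nabla\psi_\sigma|^2\le\lambda\int_M\psi_\sigma^2 .
\]
\end{lemma}

\begin{proof}
Fix $y\in M$ and put $\phi_y=\phi(\dist(\cdot,y))$. Up to a null set, $M$ is parametrized by polar coordinates $(s,\xi)$ about $y$ with $0<s<c(\xi)$. Here $c(\xi)$ is the cut distance if $M$ is closed, and the distance to $\partial M$ along the ray if $M$ is a convex domain. The volume element $A(s,\xi)\,ds\,d\xi$ satisfies $\partial_sA/A\le(d-1)/s$, by Bishop's inequality in the first case and with equality in the second.

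Let $\eta\ge0$ be Lipschitz, and put $\ell=\min\{c(\xi),r\}$. Since $\phi'\le0$,
\[
\int_0^\ell\phi'\,\partial_s\eta\,A\,ds
=\bigl(\phi'\eta A\bigr)\big|_{s=\ell^-}
-\int_0^\ell\Bigl(\phi''+\frac{\partial_sA}A\phi'\Bigr)\eta A\,ds
\le\lambda\int_0^\ell\phi\,\eta A\,ds .
\]
Integration in $\xi$ gives
\begin{equation}\label{eq:weak-sub}
\int_M\nabla\phi_y\cdot\nabla\eta\le\lambda\int_M\phi_y\eta .
\end{equation}
If $\sigma$ is a convex combination of Dirac masses in $M$, take $\eta=\psi_\sigma$ in \eqref{eq:weak-sub} and average over $y$. This proves the lemma for such $\sigma$. These measures are weakly dense among the probability measures on $\overline M$. The general case follows because the Dirichlet energy is lower semicontinuous under uniform convergence.
\end{proof}

\subsection{Separated measures}

We now take $r=D_k(M)/2$ in the definition of $\phi$.

\begin{lemma}\label{lem:separated}
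There are probability measures $\sigma_+$ and $\sigma_-$ on $\overline M$ such that
\[
\dist(\supp\sigma_+,\supp\sigma_-)\ge2r
\]
and $\widehat\psi_{\sigma_+}-\widehat\psi_{\sigma_-}$ is orthogonal to $u_0,\dots,u_{k-1}$.
\end{lemma}

\begin{proof}
Given $\eps>0$, choose a competitor $F$ in \eqref{eq:Dk} with $\osc F_\theta\ge2r-\eps$ for all $\theta$. Let $\sigma_\theta$ be the probability measure whose density is proportional to
\[
\bigl(F_\theta-\max F_\theta+\eps\bigr)_+ .
\]
It depends continuously on $\theta$. We have $F_\theta\ge\max F_\theta-\eps$ on $\supp\sigma_\theta$. Because $F$ is odd, we also have $F_\theta\le\min F_\theta+\eps$ on $\supp\sigma_{-\theta}$. As $F_\theta$ is $1$-Lipschitz,
\begin{equation}\label{eq:separation}
\dist(\supp\sigma_\theta,\supp\sigma_{-\theta})\ge2r-3\eps .
\end{equation}

The function $g_\theta=\widehat\psi_{\sigma_\theta}-\widehat\psi_{\sigma_{-\theta}}$ has mean zero, and it is continuous and odd in $\theta$. The Borsuk--Ulam theorem, applied to
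\[
\theta\longmapsto\Bigl(\int_Mg_\theta u_i\Bigr)_{i=1}^{k-1},
\]
gives a point $\theta_\eps$ for which $g_{\theta_\eps}$ is orthogonal to $u_0,\dots,u_{k-1}$.

Choose a sequence $\eps\to0$ along which $\sigma_{\theta_\eps}$ and $\sigma_{-\theta_\eps}$ converge weakly, and call the limits $\sigma_+$ and $\sigma_-$. The orthogonality relations pass to the limit. Each point in the support of a weak limit is a limit of points in the approximating supports. Thus \eqref{eq:separation} gives the required distance.
\end{proof}

\section{Proof of Theorems~\ref{thm:mono} and~\ref{thm:main}}\label{sec:proof}

We first deduce the two inequalities in \eqref{eq:main} from Section~\ref{sec:estimates}. We then exclude equality in the upper bound and check optimality. Theorem~\ref{thm:mono} follows from the monotonicity of $D_k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u$ and $f$ be given by Lemma~\ref{lem:selection}. Eigenfunctions are smooth in $M$, so Lemma~\ref{lem:transport} applies and yields
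\[
1=\int_Mu^2\le\frac{D_k(M)^2}{\pi^2}\int_M|\nabla u|^2\le\frac{D_k(M)^2}{\pi^2}\,\mu_k(M).
\]
This is the lower bound.

For the upper bound, take $r=D_k(M)/2$ and the measures $\sigma_\pm$ of Lemma~\ref{lem:separated}. Put
\[
g=\widehat\psi_{\sigma_+}-\widehat\psi_{\sigma_-},
\qquad
U_\pm=\{x:\dist(x,\supp\sigma_\pm)<r\}.
\]
The open sets $U_+$ and $U_-$ are disjoint, and $\psi_{\sigma_\pm}$ vanishes outside $U_\pm$. Hence $g\ne0$, and Lemma~\ref{lem:subsolution} gives $\int_M|\nabla g|^2\le\lambda\int_Mg^2$. By \eqref{eq:variational},
\[
\mu_k(M)\le\lambda=\frac{4j^2}{D_k(M)^2}.
\]

Suppose now that $M=\Omega$ is a convex domain and that $\mu_k(\Omega)=\lambda$. Then $g$ is a minimizer in \eqref{eq:variational}. It therefore solves $\Delta g+\lambda g=0$ and is real analytic in $\Omega$. On $\R^d$, the distribution $(\Delta+\lambda)\phi(|x|)$ is a positive multiple of the surface measure $\omega$ of $\partial B(0,r)$. Since $g=\widehat\psi_{\sigma_+}$ on $\Omega\cap U_+$, the measure $\omega*\sigma_+$ vanishes there. Its support is $\supp\sigma_++\partial B(0,r)$, so
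\[
\Omega\cap\partial B(y,r)\cap B(y',r)=\emptyset,
\qquad y,y'\in\supp\sigma_+ .
\]
The sets $\Omega\cap B(y,r)$ and $\Omega\cap B(y',r)$ are connected. It follows that they are either equal or disjoint.

If they are equal, so are their relative boundaries $\Omega\cap\partial B(y,r)$ and $\Omega\cap\partial B(y',r)$. These are nonempty, because the connected set $\Omega$ meets both $B(y,r)$ and $U_-$. For $d\ge2$, a nonempty open piece of a sphere determines its center. Thus $y=y'$.

Fix $y\in\supp\sigma_+$. We have shown that no other point of $\supp\sigma_+$ contributes to $\psi_{\sigma_+}$ on $\Omega\cap B(y,r)$. Hence $g=aJ(j|x-y|/r)$ there, with $a>0$. By analyticity, this holds throughout $\Omega$. In the same way, $g=-bJ(j|x-y''|/r)$ with $b>0$ and $y''\in\supp\sigma_-$. These two entire functions then agree on $\R^d$. However, $J^2+J'^2$ is strictly decreasing for $d\ge2$, so $|J(s)|<1$ for $s>0$. The first function has its maximum modulus only at $y$, and the second only at $y''\ne y$. This contradiction proves that the upper bound is strict.

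Finally, let $\Omega=(0,1)\times(0,\eps)^{d-1}$ with $\eps<1/k$. Then $\mu_k(\Omega)=k^2\pi^2$. Cutting $\Omega$ into $k$ equal boxes and applying Lemma~\ref{lem:Dk}(iii), we get
\[
\mu_k(\Omega)D_k(\Omega)^2\le\pi^2\bigl(1+(d-1)k^2\eps^2\bigr).
\]
Letting $\eps\to0$ shows that $\pi^2$ is optimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
The closures of the given sets cover $\overline M$. Combine Lemma~\ref{lem:Dk}(iii) with the lower bound in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
By Lemma~\ref{lem:Dk}(i), $D_k(\Omega_1)\le D_k(\Omega_2)$. Theorem~\ref{thm:main} then gives
\[
\mu_k(\Omega_1)\ge\frac{\pi^2}{D_k(\Omega_1)^2}\ge\frac{\pi^2}{D_k(\Omega_2)^2}>\frac{\pi^2}{4j^2}\,\mu_k(\Omega_2).
\]

For optimality we use the example of \cite{FK25}. By \cite{Kro99}, there are convex domains $\Omega_2$ of diameter $1$ with $\mu_1(\Omega_2)$ arbitrarily close to $4j^2$. Each contains thin boxes $\Omega_1$ of length arbitrarily close to $1$, for which $\mu_k(\Omega_1)$ is arbitrarily close to $k^2\pi^2$. Since $\mu_k(\Omega_2)\ge\mu_1(\Omega_2)$,
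\begin{equation}\label{eq:segment}
\alpha_{k,d}\le\frac{k^2\pi^2}{4j^2}.
\end{equation}
The case $k=1$ completes the proof.
\end{proof}

\appendix
\section{Near-optimality for every index}\label{sec:order}

This appendix proves Theorem~\ref{thm:order}. For a bounded convex domain $\Omega$ and $\kappa>0$, put
\[
N(\Omega,\kappa)=\#\{i\ge0:\mu_i(\Omega)\le\kappa^2\}.
\]
We need three lemmas. The first is a dimension-free bound on $N$.

\begin{lemma}\label{lem:count}
If $\diam\Omega\le D$, then $N(\Omega,\kappa)\le e^{2\kappa D}$.
\end{lemma}

\begin{proof}
Assume first that $\Omega$ is smooth, and let $P_t=e^{t\Delta}$ be its Neumann heat semigroup. Wang's Harnack inequality (\cite{Wan97}; see \cite[Chapter 3]{Wan14} for convex boundary) states that
\[
(P_tf(x))^2\le e^{|x-y|^2/(2t)}P_t(f^2)(y),\qquad x,y\in\Omega,
\]
for bounded $f$. Averaging over $y$ gives $(P_tf(x))^2\le e^{D^2/(2t)}|\Omega|^{-1}\int_\Omega f^2$. The heat kernel therefore satisfies $p_{2t}(x,x)\le e^{D^2/(2t)}/|\Omega|$. With $s=2t$, we obtain
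\[
N(\Omega,\kappa)\,e^{-s\kappa^2}\le\sum_{i\ge0}e^{-s\mu_i}\le e^{D^2/s}.
\]
Now choose $s=D/\kappa$.

In general, exhaust $\Omega$ by smooth convex domains $\Omega_n$. Restricting the eigenfunctions of $\Omega$ shows that $\limsup_n\mu_i(\Omega_n)\le\mu_i(\Omega)$. For $\kappa'>\kappa$ and large $n$, we thus have $N(\Omega,\kappa)\le N(\Omega_n,\kappa')\le e^{2\kappa'D}$. Let $\kappa'\to\kappa$.
\end{proof}

The second lemma supplies $d$ test functions inside one ball.

\begin{lemma}\label{lem:local}
Suppose that a bounded convex domain $\Omega\subset\R^d$, $d\ge2$, contains a segment $[y,y+\rho e]$ with $|e|=1$. Then there are $d$ nonzero Lipschitz functions on $\Omega$ that vanish outside pairwise disjoint subsets of $B(y,\rho)$ and have Rayleigh quotients at most $1800\,d^2/\rho^2$.
\end{lemma}

\begin{proof}
Assume that $y=0$. Put $s=|x|^2/\rho^2$ and $\psi=(1-s)_+^d$, which is of class $C^{1,1}$. Since $4d(d-1)\ge2d^2$, in $B(0,\rho)$ we have
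\begin{align*}
-\rho^2\Delta\psi&=(1-s)^{d-2}\bigl(2d^2(1-s)-4d(d-1)s\bigr)\\
&\le2d^2(1-s)^{d-2}(1-2s)\le2d^2\psi .
\end{align*}
Convexity gives $\partial_\nu\psi\le0$ on $\partial\Omega$. Hence, for every Lipschitz function $g$,
\begin{equation}\label{eq:ground}
\int_\Omega|\nabla(\psi g)|^2
=\int_\Omega\nabla\psi\cdot\nabla(\psi g^2)+\int_\Omega\psi^2|\nabla g|^2
\le\frac{2d^2}{\rho^2}\int_\Omega\psi^2g^2+\int_\Omega\psi^2|\nabla g|^2 .
\end{equation}

Let $h(t)$ be the integral of $\psi^2$ over $\Omega\cap\{x\cdot e=t\}$. Up to a constant factor, $h(t)$ is the volume of a hyperplane section of the convex set
\[
\{(x,z)\in\Omega\times\R^{2d}:|z|<1-|x|^2/\rho^2\}.
\]
By Brunn's theorem, $h^{1/(3d-1)}$ is positive and concave on $(0,\rho)$. Consequently $|(\log h)'|\le9d/\rho$ on $[\rho/3,2\rho/3]$.

Divide this interval into $d$ intervals of length $\rho/(3d)$. On each of them, $h$ varies by a factor of at most $\exp(3)$. Let $g_i$ be the first Dirichlet eigenfunction of the $i$-th interval, extended by zero. Then
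\[
\int hg_i'^2\le\exp(3)\Bigl(\frac{3\pi d}{\rho}\Bigr)^2\int hg_i^2 .
\]
Since $2+9\pi^2\exp(3)<1800$, \eqref{eq:ground} shows that the functions $\psi(x)g_i(x\cdot e)$ have the required properties.
\end{proof}

The third lemma gives a thin cone with few eigenvalues below a multiple of the squared dimension.

\begin{lemma}\label{lem:cone}
Let $m\ge1$ and $n\ge8m$ be integers. Put $R=4m/n$, $\eps=R/2$ and
\[
\mathcal C=\{(x,y)\in\R^m\times\R^n:|x|+|y|/\eps<1\}.
\]
Then $N(\mathcal C,n/5)\le e^{12m}$.
\end{lemma}

\begin{proof}
Write $r=|x|$ and $\chi=\min\{1,r/R\}$, and consider the vector field
\[
Y=\frac n2\,\chi\,\Bigl(\frac xr,-\frac y{1-r}\Bigr).
\]
It is tangent to $\partial\mathcal C$ almost everywhere. We have $\Div_x(\chi x/r)\le m/R=n/4$, $|y|\le\eps(1-r)$ and $\eps\le1/4$. Therefore
\[
\Div Y\le\frac{n^2}8-\frac{n^2}2\chi,
\qquad
|Y|^2\le\frac{17}{64}n^2\chi .
\]
With $G=\mathcal C\cap\{r<R\}$, this gives
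\[
-\Div Y-|Y|^2\ge\frac{n^2}{64}\,(7-15\cdot\mathbf 1_G).
\]

Let $u$ be smooth on $\overline{\mathcal C}$. Integrate $|\nabla u-uY|^2\ge0$ over $\mathcal C\cap\{r<1-\delta\}$, where $Y$ is Lipschitz, and integrate the cross term by parts. The only boundary term lies on $\{r=1-\delta\}$, and it is $O(\delta^n)$. Letting $\delta\to0$, we find
\begin{equation}\label{eq:hardy}
\int_{\mathcal C}|\nabla u|^2\ge\frac{7n^2}{64}\int_{\mathcal C}u^2-\frac{15n^2}{64}\int_Gu^2 .
\end{equation}
By density, \eqref{eq:hardy} holds on $H^1(\mathcal C)$.

The set $G$ is convex, and its diameter is at most $2R+2\eps=12m/n$. Lemma~\ref{lem:count} gives $N(G,n/2)\le e^{12m}$. Thus $\int_Gu^2\le4n^{-2}\int_G|\nabla u|^2$ on a subspace of $H^1(\mathcal C)$ of codimension at most $e^{12m}$. On this subspace, \eqref{eq:hardy} yields
\[
\int_{\mathcal C}|\nabla u|^2\ge\frac{7n^2}{124}\int_{\mathcal C}u^2 .
\]
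Since $7/124>1/25$, the lemma follows from the min--max principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Put $q=\min\{k,d\}$. We begin with the lower bound. Let $\Omega_1\subset\Omega_2$ be bounded convex domains, and set
\[
\kappa=\sqrt{\mu_k(\Omega_1)},\qquad r=\frac{\log(1+q)}{8\kappa}.
\]
Choose a maximal set of points $y_1,\dots,y_P\in\Omega_1$ at mutual distances at least $r$. Their Voronoi cells in $\Omega_1$ are convex and have diameter at most $2r$. Neumann bracketing and Lemma~\ref{lem:count} give
\[
k+1\le N(\Omega_1,\kappa)\le Pe^{4\kappa r}=P\sqrt{1+q}.
\]
Since $q\le k$, we have $P\ge2$. Since $\sqrt{1+q}\le d$, we also have $Pd\ge k+1$.

Each $y_i$ is therefore the endpoint of a segment of length $r/2$ in $\Omega_2$, and the balls $B(y_i,r/2)$ are disjoint. Lemma~\ref{lem:local} provides at least $k+1$ test functions on $\Omega_2$ that are nonzero on disjoint sets. Hence
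\[
\mu_k(\Omega_2)\le\frac{7200\,d^2}{r^2}
=\frac{64\cdot7200\,d^2}{\log^2(1+q)}\,\mu_k(\Omega_1),
\]
which is the lower bound.

We turn to the upper bound. For $d<100$ it follows from $\alpha_{k,d}\le1$. For $d\ge100$ and $k<e^{13}$ it follows from \eqref{eq:segment} and $j>d/2-1$. In the remaining case, set
\[
m=\min\Bigl\{\Bigl\lfloor\frac{\log k}{13}\Bigr\rfloor,\lceil\log d\,\rceil\Bigr\},
\qquad n=d-m-1,\qquad L=\frac{ke^{-12m}-1}d .
\]
Then $1\le m\le2\log(1+q)$, $n\ge\max\{8m,d/2\}$ and $L>0$. With $\mathcal C$ and $\eps$ as in Lemma~\ref{lem:cone}, define
\begin{align*}
\Omega_1&=\Bigl(-\frac1{2\sqrt m},\frac1{2\sqrt m}\Bigr)^m\times\{y\in\R^n:|y|<\eps/2\}\times(0,L),\\
\Omega_2&=\mathcal C\times(0,L).
\end{align*}
These are convex domains in $\R^d$, and $\Omega_1\subset\Omega_2$. By separation of variables and Lemma~\ref{lem:cone},
\[
N(\Omega_2,n/5)\le e^{12m}\Bigl(1+\frac{nL}{5\pi}\Bigr)\le e^{12m}(1+dL)=k .
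\]
Thus $\mu_k(\Omega_2)>n^2/25\ge d^2/100$.

Let $K=\lceil e^{26}\rceil$. The spectrum of $\Omega_1$ contains the numbers
\[
\pi^2m(\ell_1^2+\dots+\ell_m^2)+\pi^2p^2/L^2
\]
for all integers $0\le\ell_i<K$ and $0\le p\le L$. Counted with multiplicity, there are $K^m(1+\lfloor L\rfloor)$ of them, and each is at most $2\pi^2K^2m^2$. This count exceeds $k$. Indeed, if $m=\lfloor(\log k)/13\rfloor$, then $k<e^{13(m+1)}\le K^m$. Otherwise $d\le e^m$, and
\[
k=e^{12m}(1+dL)\le2e^{13m}(1+\lfloor L\rfloor)<K^m(1+\lfloor L\rfloor).
\]
Hence $\mu_k(\Omega_1)\le2\pi^2K^2m^2$, and
\[
\alpha_{k,d}\le\frac{200\pi^2K^2m^2}{d^2}\le800\pi^2K^2\,\frac{\log^2(1+q)}{d^2}.\qedhere
\]
\end{proof}

\end{document}
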